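\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{question}[theo]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\pr}{{\rm pr}}

\title{Quotients of symmetric powers and degrees of points\\ on Fano manifolds over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Coray type bounds for Fano manifolds already fail over function fields of complex surfaces, which is the smallest possible transcendence degree. For example, every odd integer is the least odd degree of a point of one explicit diagonal quartic threefold, over a suitable finite extension of $\C(s,t)$. For hypersurfaces of prime power degree $\geq 4$ and dimension $\geq 2$, a bound exists in a given transcendence degree exactly when the Tsen--Lang theorem provides a rational point. Over function fields of curves, the bound fails for every variety of index $>1$ with trivial Albanese torsor. The reason is that a non-uniruled quotient of a symmetric power $X^{(N)}$ either has dimension at least $N-q(X)$ or comes from the Albanese variety.
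\end{abstract}

\section{Introduction}
\subsection{Presentation of the results}

All fields below have characteristic $0$, and varieties are geometrically integral. Rational connectedness and uniruledness refer to a smooth projective model over an algebraic closure; a point is rationally connected and is not uniruled. By a \emph{function field of dimension $m$} we mean the function field of a complex variety of dimension $m$. The index $i(X)$ of a variety $X$ is the gcd of the degrees of its closed points. A class of varieties, defined over possibly different fields, has a \emph{Coray bound} if there is an integer $B$ such that each member of index $1$ has closed points of degrees $\leq B$ whose gcd is $1$.

Coray \cite{coray} found such a bound for cubic surfaces, and Colliot-Th\'el\`ene \cite{colliot} did so for del Pezzo surfaces. The following two recent results go in opposite directions. The first completes the work of Coray and Voisin \cite{voisindp}.

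\begin{theo}\label{known}
(i) (Alexeev--Schreieder \cite{AS}) A cubic surface of index $1$ has a rational point.

(ii) (Voisin \cite{voisin}) Let $X/K$ be the generic complex quartic threefold and let $N\geq 7$ be odd. Over the function field of the symmetric power $X^{(N)}$, the least odd degree of a closed point of $X$ is $N$.
\end{theo}

The field in (ii) has transcendence degree $69+3N$ over $\C$. This growth is built into the proof, which rests on a differential form, in characteristic $2$, whose rank is proportional to $N$. Voisin points out the size of these fields in \cite{voisin}. One is led to ask whether the phenomenon depends on it.

\begin{question}\label{question}
Do Fano hypersurfaces of given degree and dimension have a Coray bound over function fields of given dimension? Does a given variety have a Coray bound over the finite extensions of its ground field?
\end{question}

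Over a function field of dimension $1$, every Fano manifold has a rational point \cite{GHS}. Our first result shows that both answers are negative from dimension $2$ on.

Let $r\geq 2$ be an integer. For $0\leq i<r^m$, write $i=i_1+i_2r+\dots+i_mr^{m-1}$ in base $r$ and set $t^{[i]}=t_1^{i_1}\cdots t_m^{i_m}$.

\begin{theo}\label{fano}
(i) Let $r\geq 4$ be a power of a prime $p$, let $d$ be a multiple of $r$, and assume $4\leq n+2\leq r^m$. Let $X\subset\mathbb{P}^{n+1}$ be the smooth hypersurface over $K=\C(t_1,\dots,t_m)$ with equation
$$\sum_{i=0}^{n+1}t^{[i]}x_i^d=0.$$
For every $N\geq 1$, there is a finite extension $K'$ of $K$ such that $X_{K'}$ has a closed point of degree $N$, and all its closed points of degree $<N$ have degree divisible by $p$.

(ii) The same holds, with $p=2$ and $K=\C(s,t)$, for the quartic double solid $w^2=t(x_0^4+sx_1^4+s^2x_2^4+s^3x_3^4)$.
\end{theo}

Every $d\geq 4$ other than $6$ has a divisor $r$ as in (i). The first Fano case is the quartic threefold
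$$x_0^4+sx_1^4+s^2x_2^4+s^3x_3^4+tx_4^4=0$$
over $\C(s,t)$. Function fields of surfaces suffice for quartics of dimension up to $14$.

If $N$ is prime to $d$, then $X_{K'}$ has index $1$. On the other hand, by the Tsen--Lang theorem \cite{lang}, a form of degree $d$ in more than $d^m$ variables over a function field of dimension $m$ has a nontrivial zero. Taking $r=d$, we get a complete answer for prime power degrees $\geq 4$.

\begin{coro}\label{sharp}
Let $d\geq 4$ be a prime power, $n\geq 2$ and $m\geq 1$. Smooth hypersurfaces of degree $d$ and dimension $n$ over function fields of dimension $m$ have a Coray bound if and only if $n+2>d^m$.
\end{coro}

Behind these examples lies a statement about arbitrary varieties over function fields of curves. For a smooth projective variety $X$, let $q(X)=h^0(X,\Omega^1_X)$. Let $A_1$ be the Albanese torsor of $X$ and let $A_N$ be its $N$-th multiple. There is a canonical morphism
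$$a_N:X^{(N)}\rightarrow A_N,$$
which becomes the sum of the Albanese maps once a base point is chosen.

\begin{theo}\label{curve}
Let $F$ be a function field of dimension $1$. Let $X$ be a smooth projective $F$-variety of positive dimension, and let $V$ be a projective $F$-scheme with $V(F)=\emptyset$. Assume that $N>\dim V+q(X)$ and $A_N(F)\neq\emptyset$. Then there is a finite extension $F'$ of $F$ such that $X_{F'}$ has a closed point of degree $N$ and $V(F')=\emptyset$.
\end{theo}

The assumption on $A_N$ cannot be dropped, as one sees by taking $V=A_N$. It is automatic if $q(X)=0$. Taking for $V$ a union of symmetric powers of $X$ gives the following.

\begin{coro}\label{general}
Let $X$ be a smooth projective variety of dimension $n$ over a function field $F$ of dimension $1$, with $A_1(F)\neq\emptyset$ and $i(X)>1$. For every $N>n+q(X)$, there is a finite extension $F'$ of $F$ such that $X_{F'}$ has a closed point of degree $N$, and all its closed points of degree $<(N-q(X))/n$ have degree divisible by $i(X)$. In particular, $X$ has no Coray bound over the finite extensions of $F$.
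\end{coro}

No holomorphic forms are required here. For instance, Ottem and Suzuki \cite{OS} constructed Enriques surfaces of even index over $\C(t)$. Hence there are Enriques surfaces of index $1$ over function fields of curves whose least odd degree of a point is arbitrarily large. Starr \cite{starr} had constructed one of index $1$ without a rational point.

Theorem \ref{curve} is deduced from the following geometric result. When $X$ is a curve, it is a consequence of Abel's theorem, as the general fiber of $a_N$ is then a projective space.

\begin{theo}\label{quotient}
Let $X$ be a smooth projective variety over a field $K$, and let $\phi:X^{(N)}\dashrightarrow Z$ be a dominant rational map to a non-uniruled variety. If $\dim Z+q(X)<N$, then $\phi$ factors through $a_N$. In particular, if $q(X)=0$, every variety of dimension $<N$ dominated by $X^{(N)}$ is rationally connected.
\end{theo}

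The second assertion follows from the first, applied to the maximal rationally connected (MRC) quotient. For a $K3$ surface $X$, Lin \cite{lin} proved that all varieties of dimension $<2N$ dominated by $X^{(N)}$ are rationally connected; see \cite{LP} for other $K$-trivial varieties.

Theorem \ref{quotient} also bears on the second notion studied in \cite{voisin}. There, $X$ is said to have \emph{bounded} $\CH_0$ if, for some integer $M$, every $0$-cycle of degree $\geq M$ over any extension of the ground field is rationally equivalent to an effective one. We write $\CH_0(-)_0$ for the subgroup of degree $0$.

\begin{theo}\label{bounded}
Let $X$ be a smooth projective complex variety with bounded $\CH_0$. Then there are a smooth projective variety $W$ and a surjective morphism $W\rightarrow{\rm Alb}(X)$ with rationally connected general fiber, such that $\CH_0(X_L)_0$ is a direct summand of $\CH_0(W_L)_0$ for every field $L\supseteq\C$.
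\end{theo}

\begin{rema}{\rm
We do not settle the question of Coray bounds for cubic hypersurfaces raised in \cite{voisin}. Our construction starts from a hypersurface of dimension $\geq 2$ without points over the function field of a curve, and no cubic has this property. Also, the field $K'$ in Theorem \ref{fano} depends on $N$. We make no claim about $\C(s,t)$ itself or about number fields, but see Corollary \ref{single} for a single algebraic extension of $\C(s,t)$.}
\end{rema}

\subsection{Overview of the methods and organization of the paper}

\subsubsection{Replacing holomorphic forms by positivity}
The arguments of Mumford \cite{mumford}, Roitman \cite{roitman} and Voisin \cite{voisin} use the rank of a form to show that a map defined on $X^{(N)}$ has a large image. In Section \ref{secquot} we use instead the pseudo-effectivity of the canonical class of the image. It forces the differential of $\phi$ along a redundant factor of $X^N$ to be given by holomorphic $1$-forms. Symmetry then yields Theorem \ref{quotient}.

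\subsubsection{Specializing the generic point of degree $N$}
As in \cite{voisin}, we start from the generic point of degree $N$, defined over $F(X^{(N)})$. By the theorem of Graber, Harris, Mazur and Starr \cite{GHMS}, it can be specialized to a finite extension of $F$ without creating a point on $V$, provided $V$ has no rationally connected subvariety over $F(X^{(N)})$. In Section \ref{secdeg} we exclude such subvarieties by applying Theorem \ref{quotient} to the MRC quotient of the locus they sweep out in $V$.

\subsubsection{Passing to Fano manifolds}
The classical valuation argument for normic forms \cite{lang} carries lower bounds on degrees of points from non-Fano hypersurfaces over $F$ to Fano hypersurfaces over $F(t)$. To obtain the exact value $N$ in Theorem \ref{fano}, we use a rank argument in Mumford's style together with a theorem of Esnault, Levine and Wittenberg \cite{ELW}. Theorem \ref{bounded} is proved in Section \ref{secbounded}.

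\section{Non-uniruled quotients of symmetric powers}\label{secquot}

This section is devoted to Theorem \ref{quotient}. In the two lemmas below, $X$ is a smooth projective complex variety of dimension $n$, and $\alpha_1,\dots,\alpha_q$ is a basis of $H^0(X,\Omega^1_X)$. The first lemma is a rigidity statement for families of dominant rational maps. For surjective morphisms onto non-uniruled varieties, a much more precise description is due to Hwang, Kebekus and Peternell \cite{HKP}.

\begin{lemm}\label{rigid}
Let $Y$ and $Z$ be smooth projective complex varieties, with $Z$ non-uniruled of dimension $z$, and let $\phi:X\times Y\dashrightarrow Z$ be a rational map. Let $v_1,\dots,v_z$ be rational vector fields on $Y$ such that the $d\phi(v_j)$ form a basis of $\phi^*T_Z$ at the generic point of $X\times Y$. Let $\omega_1,\dots,\omega_z$ be the dual basis, viewed as rational $1$-forms on $X\times Y$. Then
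$$\omega_k=\beta_k+\sum_{l=1}^q c_{kl}\,\alpha_l,$$
where $\beta_k$ is a rational $1$-form on $Y$ and $c_{kl}\in\C(Y)$.
\end{lemm}

\begin{proof}
Let $P\subset X\times Y$ be the domain of definition of $\phi$. Its complement has codimension $\geq 2$. Choose a projective birational morphism $\pi:T\rightarrow X\times Y$, with $T$ smooth, which is an isomorphism over $P$ and such that $\psi=\phi\circ\pi$ is a morphism. By \cite{BDPP}, $K_Z$ is pseudo-effective. As $\psi$ is surjective, $\psi^*K_Z$ is pseudo-effective, and so is its restriction to the fiber $T_y$ over a very general point $y\in Y$. For such $y$, the morphism $\pi_y:T_y\rightarrow X$ is birational, and $X\setminus P_y$ has codimension $\geq 2$. The class
$$\lambda_y=\pi_{y*}(\psi^*K_Z|_{T_y})$$
is thus pseudo-effective on $X$.

Let $U\subset Y$ be a dense affine open set on which the $v_j$ are regular. Then $\delta=d\phi(v_1)\wedge\dots\wedge d\phi(v_z)$ is a nonzero section of $\phi^*K_Z^{-1}$ on $P\cap(X\times U)$. For very general $y$, the closure in $X$ of the zero divisor of $\delta|_{P_y}$ is effective of class $-\lambda_y$. Intersecting with the $(n-1)$-th power of an ample class, we see that it is zero. So the zero divisor of $\delta$ does not dominate $U$, and after shrinking $U$ we may assume that $\delta$ vanishes nowhere.

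The forms $\omega_k$ are now regular on $P\cap(X\times U)$, hence on $X\times U$ by Hartogs' theorem. We conclude by the K\"unneth formula
$$H^0(X\times U,\Omega^1)=H^0(U,\Omega^1_U)\oplus\bigl(\mathcal{O}(U)\otimes H^0(X,\Omega^1_X)\bigr).\qedhere$$
\end{proof}

The second lemma is classical for large $N$ (compare \cite{roitman}). We include a proof for the sake of the bound.

\begin{lemm}\label{sum}
(i) No nonzero holomorphic $1$-form on $X$ vanishes at $q$ general points.

(ii) If $N>q$, the sum map $\sigma:X^N\rightarrow A={\rm Alb}(X)$ is surjective, with geometrically integral generic fiber.
\end{lemm}

\begin{proof}
Imposing vanishing at a general point lowers the dimension of any nonzero space of forms. This gives (i).

For (ii), we may assume $q>0$. The point $(x_1,\dots,x_N)$ is critical for $\sigma$ if and only if some nonzero $1$-form vanishes at all the $x_i$. The critical locus therefore has dimension at most $(q-1)+N(n-1)\leq Nn-2$. In particular $\sigma$ is surjective. Let $X^N\rightarrow A'\rightarrow A$ be its Stein factorization. Each prime divisor of $A'$ is dominated by a prime divisor of $X^N$, at whose generic point $\sigma$ is smooth. So $A'\rightarrow A$ is unramified in codimension $1$, hence \'etale by purity. As $\pi_1(X^N)\rightarrow\pi_1(A)$ is surjective, $A'=A$. The general fiber of $\sigma$ is thus connected, and it is smooth.
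\end{proof}

\begin{proof}[Proof of Theorem \ref{quotient}]
We may assume that $Z$ is smooth and projective, of dimension $z>0$. By Lemma \ref{sum}(ii) and the Lefschetz principle, $K(A_N)$ is algebraically closed in $K(X^{(N)})$. It is thus enough to show that the elements of $K(Z)$ are algebraic over $K(A_N)$. This property is insensitive to extension of the ground field, so we may assume $K=\C$.

We view $\phi$ as a symmetric rational map on $X^N$. Let $E=\C(X^N)$, and let $\mathcal{N}\subset\Omega^1_{E/\C}$ be the $E$-subspace spanned by $\phi^*\Omega^1_Z$. It is stable under $\mathfrak{S}_N$. For $\omega\in\Omega^1_{E/\C}$, let $\omega^{(i)}$ be the component of $\omega$ along the $i$-th factor.

At the generic point, the images under $d\phi$ of the tangent spaces of the $N$ factors span $\phi^*T_Z$. So $z$ of them already span it, and by symmetry the last $z$ do. We can thus choose rational vector fields $v_1,\dots,v_z$ on the product $X^z$ of the last $z$ factors such that the $d\phi(v_j)$ form a basis. Let $\omega$ be a member of the dual basis of $\mathcal{N}$, and let $I=\{1,\dots,N-z\}$.

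For each $i\in I$, we apply Lemma \ref{rigid} to the $i$-th factor, $Y$ being the product of the other factors. We find that $\omega^{(j)}$ is independent of $x_i$ for $j\neq i$, and that
$$\omega^{(i)}=\sum_l c_{il}\,\pr_i^*\alpha_l$$
with $c_{il}$ independent of $x_i$. Coefficients with this last property are unique, as the $\alpha_l$ are linearly independent over $\C$. Since $\omega^{(i)}$ is independent of $x_j$ for all $j\in I\setminus\{i\}$, so are the $c_{il}$. Hence $c_{il}\in\C(X^z)$. The permutations of $I$ preserve $\mathcal{N}$ and each $v_j$, so they fix $\omega$. It follows that $c_{il}$ does not depend on $i\in I$.

Taking linear combinations, we get for every $\omega\in\mathcal{N}$ elements $c_1^I,\dots,c_q^I\in E$ such that
\begin{equation}\label{eqI}
\omega^{(i)}=\sum_l c_l^I\,\pr_i^*\alpha_l\quad\text{for all } i\in I.
\end{equation}
As $\mathcal{N}$ is stable under $\mathfrak{S}_N$, the same holds for every subset $I\subset\{1,\dots,N\}$ with $N-z$ elements.

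By Lemma \ref{sum}(i), any $q$ of the equations (\ref{eqI}) determine the $c^I_l$. Two subsets which differ by the exchange of one element share $N-z-1\geq q$ elements, so they give the same coefficients. Hence $c_l=c_l^I$ is independent of $I$, and
$$\omega=\sum_l c_l\sum_{i=1}^N\pr_i^*\alpha_l.$$
Each form $\sum_i\pr_i^*\alpha_l$ is the pull-back by $\sigma$ of a $1$-form on $A$. Thus, for $f\in\C(Z)$, the differential $df$ vanishes in $\Omega^1_{E/\C(A)}$. This means that $f$ is algebraic over $\C(A)$.
\end{proof}

\section{Unboundedness of degrees of points over function fields}\label{secdeg}

We prove here Theorems \ref{curve} and \ref{fano}. The following known results will be used.

\begin{theo}\label{tools}
\begin{enumerate}
\item[(a)] (\cite{GHS}) A projective rationally connected variety over a function field of dimension $1$ has a rational point. The MRC quotient of a variety is not uniruled.
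\item[(b)] (\cite[Theorem 1.2]{HX}) Let $P\rightarrow S$ be a dominant proper morphism of $K$-varieties, with $S$ smooth and with rationally connected generic fiber. Then the fiber over any $K$-point of $S$ contains a rationally connected $K$-subvariety.
\item[(c)] (\cite[Theorem 1.3]{GHMS}) Let $\mathcal{V}\rightarrow B$ be a proper morphism of complex varieties, with $B$ normal and quasi-projective. Assume that no subvariety of $\mathcal{V}$ dominates $B$ with rationally connected general fiber. Then $\mathcal{V}$ has no section over a very general linear curve section of $B$ in a sufficiently positive projective embedding.
\item[(d)] (\cite{ELW}) The index of a smooth projective variety $W$ over $\C((s))$ divides $\chi(W,\mathcal{O}_W)$.
\end{enumerate}
\end{theo}

\begin{lemm}\label{sweep}
Let $T$ be a $K$-variety and $V$ a projective $K$-scheme. Assume that $V_{K(T)}$ contains a rationally connected subvariety. Then there are smooth projective $K$-varieties $W$ and $Z$, with $\dim W\leq\dim V$ and $Z$ non-uniruled, together with a morphism $W\rightarrow V$, a surjective morphism $\rho:W\rightarrow Z$ with rationally connected generic fiber, and a dominant rational map $T\dashrightarrow Z$.
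\end{lemm}

\begin{proof}
Let $R\subset T\times V$ be the closure of the given subvariety. It is geometrically integral, because $T$ and the generic fiber of $R\rightarrow T$ are. Let $W$ be a desingularization of the closure of the image of $R$ in $V$. Its MRC quotient is defined over $K$ \cite[IV.5]{kollarbook}. After modifying $W$, it is given by a morphism $\rho:W\rightarrow Z$ with $Z$ smooth and projective, and $Z$ is not uniruled by Theorem \ref{tools}(a).

The map $R\dashrightarrow Z$ is dominant. The images of the general geometric fibers of $R\rightarrow T$ are rationally connected and cover a dense open subset of $Z$, so they are points. The elements of $K(Z)\subset K(R)$ are therefore algebraic over $K(T)$. As $K(T)$ is algebraically closed in $K(R)$, we get $K(Z)\subset K(T)$.
\end{proof}

\begin{prop}\label{descent}
Let $X$ be a smooth projective variety and $V$ a projective scheme over a field $K$. Assume that $N>\dim V+q(X)$ and $A_N(K)\neq\emptyset$. If $V_{K(X^{(N)})}$ contains a rationally connected subvariety, then so does $V$.
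\end{prop}

\begin{proof}
We apply Lemma \ref{sweep} with $T=X^{(N)}$. As $\dim Z\leq\dim V$, Theorem \ref{quotient} provides a dominant rational map $A_N\dashrightarrow Z$. Pull back the generic fiber of $\rho$ to the generic point of $A_N$, and let $P\subset A_N\times W$ be its closure. By Theorem \ref{tools}(b), the fiber of $P$ over a $K$-point of $A_N$ contains a rationally connected subvariety. Its image in $V$ is rationally connected.
\end{proof}

\begin{lemm}\label{special}
Let $F$ be a function field of dimension $1$. Let $X$ be a smooth projective $F$-variety of positive dimension, and let $V$ be a projective $F$-scheme such that $V_{F(X^{(N)})}$ contains no rationally connected subvariety. Then there is a finite extension $F'$ of $F$ such that $X_{F'}$ has a closed point of degree $N$ and $V(F')=\emptyset$.
\end{lemm}

\begin{proof}
Let $T\subset X^{(N)}$ be the open set of reduced cycles, and let $\Gamma\subset T\times X$ be the universal cycle. It is finite \'etale of degree $N$ over $T$. It is irreducible, being dominated by an open set of $X^N$.

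Write $F=\C(C_0)$, with $C_0$ a smooth curve. We spread out $T$ to a smooth quasi-projective complex variety $B$ dominating $C_0$. After shrinking $B$, the cover $\Gamma\rightarrow T$ extends to an irreducible finite \'etale cover $B'\rightarrow B$, and $V_{F(T)}$ extends to a flat projective morphism $\mathcal{V}\rightarrow B$. Theorem \ref{tools}(c) applies to each irreducible component of $\mathcal{V}$. So $\mathcal{V}$ has no section over a very general linear curve section $C\subset B$ in a sufficiently positive embedding.

The curve $C$ dominates $C_0$, and $C\times_BB'$ is irreducible by Bertini's theorem. Thus $F'=\C(C)$ is a finite extension of $F$, and the fiber of $\Gamma$ over the generic point of $C$ is a closed point of degree $N$ of $X_{F'}$. A point of $V(F')$ would extend to a section over $C$, so there is none.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curve}]
As $V(F)=\emptyset$, the scheme $V$ contains no rationally connected subvariety, by Theorem \ref{tools}(a). By Proposition \ref{descent}, neither does $V_{F(X^{(N)})}$. We conclude by Lemma \ref{special}.
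\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
In characteristic $0$, the rational points of $X^{(M)}$ are the effective $0$-cycles of degree $M$. We apply Theorem \ref{curve} to the disjoint union $V$ of the $X^{(M)}$ with $i(X)\nmid M$ and $nM+q(X)<N$. This gives the first assertion. If $N$ is prime to $i(X)$, then $X_{F'}$ has index $1$, and letting $N$ grow gives the second.
\end{proof}

\subsection{Proof of Theorem \ref{fano}}

For hypersurfaces, the range of dimensions in Proposition \ref{descent} can be enlarged, at the cost of a weaker conclusion.

\begin{prop}\label{euler}
Let $Y$ be a smooth hypersurface of dimension $e\geq 2$ over a field $K$, and let $V$ be a projective $K$-scheme with $\dim V<eN$. If $V_{K(Y^{(N)})}$ contains a rationally connected subvariety, then there is a morphism $W\rightarrow V$, where $W$ is a smooth projective variety with $\chi(W,\mathcal{O}_W)=1$.
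\end{prop}

\begin{proof}
Let $W$ and $Z$ be given by Lemma \ref{sweep}. The generic fiber of $\rho$ is rationally connected, so $H^i(W,\mathcal{O}_W)=H^i(Z,\mathcal{O}_Z)$ for all $i$ by \cite[Theorem 7.1]{kollarhdi}. By Hodge symmetry, it suffices to show that $Z$ has no nonzero regular form of positive degree. For this we may assume $K=\C$.

Such a form would pull back to a nonzero $\mathfrak{S}_N$-invariant regular form $\eta$ on $Y^N$. As $\dim Z<eN$, there is a nonzero tangent vector $v=(v_1,\dots,v_N)$ at the generic point of $Y^N$ with $v\lrcorner\eta=0$. Since $H^0(Y,\Omega^j_Y)=0$ for $0<j<e$, the K\"unneth formula gives
$$\eta=\sum_I\eta_I,\qquad \eta_I\in\bigotimes_{i\in I}\pr_i^*H^0(Y,K_Y),$$
where $I$ runs through nonempty subsets of $\{1,\dots,N\}$. For $i\in I$, the form $v_i\lrcorner\eta_I$ has degree $e-1$ in the $i$-th factor, degree $e$ in the other factors indexed by $I$, and degree $0$ in the remaining ones. As $e\geq 2$, these multidegrees are pairwise distinct, so each $v_i\lrcorner\eta_I$ vanishes. Hence $v_i=0$ whenever $i$ belongs to some $I$ with $\eta_I\neq 0$. By symmetry every $i$ does, which contradicts $v\neq 0$.
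\end{proof}

Let $p$, $r$, $d$ and $N$ be as in Theorem \ref{fano}. We say that a form over a field $k$ has property $(*)$ if it has no nontrivial zero in any extension of $k$ whose degree is $<N$ and prime to $p$.

\begin{lemm}\label{springer}
If a form $g$ of degree $d$ has property $(*)$ over $k$, then $\sum_{j=0}^{r-1}t^jg(y_j)$, where the $y_j$ are disjoint sets of variables, has property $(*)$ over $k(t)$.
\end{lemm}

\begin{proof}
Let $L/k(t)$ have degree $<N$ and prime to $p$. There is a normalized discrete valuation $\nu$ of $L$ above $t=0$ whose ramification index $\nu(t)$ and residue degree are both prime to $p$. The residue degree is $<N$, so $g$ has no nontrivial zero over the residue field. For a nonzero vector $y$ over $L$, the integer $\nu(g(y))$ is therefore $d$ times the least valuation of a coordinate of $y$. Hence, if $y_j\neq 0$, the valuation of $t^jg(y_j)$ is congruent to $j\nu(t)$ modulo $r$. These classes are pairwise distinct, so the sum vanishes only if all the $y_j$ do.
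\end{proof}

\begin{proof}[Proof of Theorem \ref{fano}]
(i) Set $s=t_1$, $F=\C(s)$ and $b=\min(r,n+2)\geq 4$. Let $Y\subset\mathbb{P}^{b-1}_F$ be the smooth hypersurface defined by
$$g=\sum_{i=0}^{b-1}s^ix_i^d.$$
Over an extension of $\C((s))$ of degree prime to $p$, the nonzero terms of this sum have valuations which are distinct modulo $r$. So $p$ divides the index of $Y_{\C((s))}$.

Let $M<N$ be prime to $p$. We claim that $Y^{(M)}$ contains no rationally connected subvariety over $F(Y^{(N)})$. Otherwise, Proposition \ref{euler} gives a morphism $W\rightarrow Y^{(M)}$ with $\chi(W,\mathcal{O}_W)=1$. By Theorem \ref{tools}(d), $W$ has a $0$-cycle of degree $1$ over $\C((s))$, and hence so does $Y^{(M)}$. A closed point of degree $c$ of $Y^{(M)}$ yields a $0$-cycle of degree $cM$ on $Y$. So $Y_{\C((s))}$ has a $0$-cycle of degree $M$. This is a contradiction, which proves the claim.

We now apply Lemma \ref{special} to $Y$ and to the disjoint union $V$ of these $Y^{(M)}$. We get a finite extension $F'$ of $F$ such that $Y_{F'}$ has a closed point of degree $N$ and $g$ has property $(*)$ over $F'$. Let $K'=F'(t_2,\dots,t_m)$. Applying Lemma \ref{springer} successively to $t_2,\dots,t_m$, we obtain a form with property $(*)$ over $K'$. The equation of $X$ is obtained from it by setting some variables equal to zero, so it has property $(*)$ too. Finally, the point of degree $N$ remains a closed point after the purely transcendental extension $K'/F'$, and $Y_{K'}$ is a linear section of $X_{K'}$.

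(ii) Take $Y$, $g$ and $F'$ as above, with $d=r=b=4$, and let $K'=F'(t)$. The double solid $w^2=tg(x)$ contains $Y_{K'}$, so it has a closed point of degree $N$. Let $L/K'$ have odd degree $<N$, and choose $\nu$ as in the proof of Lemma \ref{springer}. For every nonzero $x\in L^4$, the valuation of $tg(x)$ is odd. So there is no $L$-point.
\end{proof}

Since $V$ is arbitrary in Theorem \ref{curve}, the construction can be iterated to produce a single field.

\begin{coro}\label{single}
There is an algebraic extension of $\C(s,t)$ over which smooth quartic threefolds have no Coray bound.
\end{coro}

\begin{proof}
We construct finite extensions $\C(s)=F_0\subset F_1\subset\cdots$. Given $F_{j-1}$, let $s_j$ be a uniformizer at one of its places, and let $Y_j$ be the surface defined by $g_j=\sum_{i=0}^3s_j^ix_i^4$. As above, $Y_j$ has even index. So the disjoint union $V_j$ of the $Y_j^{(M)}$, with $M<j$ odd, has no $F_{j-1}$-point. By induction, $V_1,\dots,V_{j-1}$ have none either. Theorem \ref{curve} gives a finite extension $F_j$ of $F_{j-1}$ over which $Y_j$ has a closed point of odd degree, while $V_1,\dots,V_j$ have no rational point.

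Let $F_\infty=\bigcup_jF_j$. Over $F_\infty(t)$, the quartic threefold $g_j+tx_4^4=0$ has index $1$. By Lemma \ref{springer}, it has no closed point of odd degree $<j$.
\end{proof}

\section{The case of varieties with bounded $\CH_0$}\label{secbounded}

We finally prove Theorem \ref{bounded}. Recall that, for smooth projective complex varieties $P$ and $Q$, a class in $\CH_0(Q_{\C(P)})$ induces homomorphisms $\CH_0(P_L)\rightarrow\CH_0(Q_L)$ for all $L\supseteq\C$, compatibly with composition (see \cite{KS}). This applies in particular to rational maps.

\begin{proof}[Proof of Theorem \ref{bounded}]
We may assume $n=\dim X>0$. Choose $x_0\in X(\C)$, and use it to identify all the $A_N$ with $A={\rm Alb}(X)$. Let $M\geq 1$ be as in the definition of boundedness, and let $N>nM+q(X)$. Denote by $\gamma_N$ the generic point of degree $N$, defined over $\C(X^{(N)})$. The cycle $\gamma_N-(N-M)x_0$ is rationally equivalent to an effective cycle, which defines a rational map
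$$\psi:X^{(N)}\dashrightarrow X^{(M)}.$$
The Albanese map respects rational equivalence, so $a_M\circ\psi=a_N$.

Let $W$ be a desingularization of the closure of the image of $\psi$, and let $Z$ be its MRC quotient. The morphism $W\rightarrow A$ induced by $a_M$ is surjective, since $a_N$ is. It factors through $Z$, as $A$ contains no rational curve. Thus $\C(A)\subset\C(Z)\subset\C(X^{(N)})$. As $\dim Z\leq nM$, Theorem \ref{quotient} gives $\C(Z)=\C(A)$. So the general fiber of $W\rightarrow A$ is rationally connected.

Let $u:X^N\dashrightarrow W$ be the map induced by $\psi$. Let $\Gamma\in\CH_0(X_{\C(W)})$ be the cycle given by $W\rightarrow X^{(M)}$. By construction,
$$\Gamma\circ u=\sum_{i=1}^N\pr_i-(N-M)x_0\quad\text{in }\CH_0(X_{\C(X^N)}).$$
Define $\iota:X\rightarrow X^N$ by $\iota(x)=(x,x_0,\dots,x_0)$. For every $\xi\in\CH_0(X_L)$, we get
$$\Gamma_*u_*\iota_*\xi=\xi+(M-1)(\deg\xi)\,x_0.$$
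Hence $\Gamma_*$ is a left inverse of $u_*\iota_*:\CH_0(X_L)_0\rightarrow\CH_0(W_L)_0$.
\end{proof}

\end{document}
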